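\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\La}{\Lambda^\alpha}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\dv}{\operatorname{div}}
\def\u{\mathbf{u}}
\def\m{\mathbf{m}}
\def\eps{\varepsilon}

\title[Swirl and blowup for the fractional Euler-Alignment system]
{Swirl destroys global regularity for the fractional Euler-Alignment system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
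\allowdisplaybreaks

\begin{abstract}
The Euler-Alignment system with the singular weight $|x|^{-n-\alpha}$ is globally regular in 1D whenever the initial density is positive. We show that this fails in two dimensions. For every $\alpha<2$ close to $2$, we construct a smooth, compactly supported perturbation of the rest state, with strictly positive density, whose solution blows up in finite time. There is no pressure and no external force. The solution is a vortex with a self-similar core, at the center of which the density tends to zero and the vorticity grows faster than $(T-t)^{-1}$. The example extends to bounded smooth data in all higher dimensions.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the fractional Euler-Alignment system
\begin{align}
&\pa_t\rho+\dv(\rho\u)=0,\label{eq:rho}\\
&\pa_t\u+\u\cdot\nabla\u=c_{n,\alpha}\,\mathrm{p.v.}\!\int_{\R^n}\frac{\u(z)-\u(x)}{|x-z|^{n+\alpha}}\rho(z)\,dz=-\La(\rho\u)+\u\La\rho,\label{eq:u}
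\end{align}
where $\La=(-\Delta)^{\alpha/2}$ and $0<\alpha<2$. It is a hydrodynamic version of the Cucker--Smale model \cite{CS}. The alignment force is a fractional viscosity whose strength is set by the density. The basic question is whether smooth data with $\inf\rho_0>0$ stay smooth for all time.

\subsection*{One dimension}
For $n=1$ and periodic data the answer is yes, for every $\alpha$. This was proved by Do, Kiselev, Ryzhik and Tan \cite{DKRT} and by Shvydkoy and Tadmor \cite{ST1,ST3}. Positivity cannot be dropped. Tan \cite{Tan} showed that data with vacuum can lose uniform $C^1$ regularity, and Arnaiz and Castro \cite{AC} obtained finite time blowup for such data when $0<\alpha<1$.

\subsection*{Several dimensions}
The 1D theory rests on the quantity $G=\dv\u-\La\rho$, which goes back to \cite{CCTT}. In general it satisfies
\begin{equation}\label{eq:G}
\pa_tG+\dv(G\u)=(\dv\u)^2-\operatorname{tr}\big((\nabla\u)^2\big).
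\end{equation}
The right hand side vanishes in 1D, so that $G/\rho$ is transported and the density stays positive. For $n\ge2$ this structure is lost. Global regularity for positive densities is listed as an open problem in \cite[Section 5]{Tan}; see \cite{TX} for a recent account.

The known results are on the side of regularity. They cover small perturbations of aligned states \cite{Sh,DMPW}, and unidirectional flows, for which the right hand side of \eqref{eq:G} is again zero. Unidirectional flows were treated by Lear and Shvydkoy \cite{LS} for $\alpha>1$, by Li, Miao, Tan and Xue \cite{LMTX} for $\alpha=1$, and by Tan and Xue \cite{TX} for $\alpha<1$. Radial flows were studied for bounded weights in \cite{TanRad}.

\subsection*{The main result}
We answer the question in the negative, in the range where the dissipation is strongest.

\begin{theorem}\label{thm:main}
Let $n=2$. There is $\alpha_0<2$ such that for every $\alpha\in(\alpha_0,2)$ there are data with
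\[\rho_0>0,\qquad \rho_0-1\in C_c^\infty(\R^2),\qquad \u_0\in C_c^\infty(\R^2),\]
for which the smooth solution of \eqref{eq:rho}--\eqref{eq:u} blows up at a finite time $T$.

More precisely, there are exponents $\gamma\in(1,\frac43)$, $\lambda\in(0,\frac12)$ and $\kappa\in(\frac{1-\lambda}2,1-\lambda)$ such that, with $\ell(t)=(\kappa(T-t))^{1/\kappa}$,
\[\rho(0,t)=(1+o(1))\ell^\gamma,\qquad \operatorname{curl}\u(0,t)=(2+o(1))\ell^{\lambda-1}\qquad\text{as }t\to T.\]
Moreover, $\ell^{-\gamma}\rho(\ell y,t)$ and $\ell^{-\lambda}\u(\ell y,t)$ converge locally uniformly to smooth profiles $R(|y|)$ and $W(|y|)y^\perp/|y|$.
\end{theorem}

The mechanism is a feedback. Rotation expels mass from the center. This lowers the viscosity there, and a less viscous core is spun faster by the surrounding fluid. The core makes infinitely many turns before time $T$, and viscosity balances the centrifugal force at leading order.

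We first find self-similar solutions of this balanced system, by perturbation from an ODE at $\alpha=2$. They form a family indexed by $\gamma$. We select a member whose radial velocity settles down away from the core. The remaining inertial terms are then controlled by a barrier for the time derivative of the momentum.

The last step removes finitely many unstable modes by a topological argument. This follows the scheme of Herrero and Vel\'azquez \cite{HV} and of Merle and Zaag \cite{MZ}. As in \cite{MRRS}, compactness replaces an explicit knowledge of the spectrum. For a related local phenomenon, central cavitation in radial compressible Navier--Stokes flows with $H^3$ data, see \cite{Cav}.

Section \ref{sec:pre} reformulates the system, and Section \ref{sec:profile} constructs the profile. Section \ref{sec:est} contains the apriori estimates. We prove Theorem \ref{thm:main} in Section \ref{sec:blowup}. Higher dimensions and the remaining questions are discussed in Sections \ref{sec:multi} and \ref{sec:discuss}.

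\section{Preliminaries}\label{sec:pre}
Until Section \ref{sec:multi}, $n=2$ and $\alpha>1.95$. A \emph{smooth solution} is one for which $1/\rho$ and all derivatives of $\rho,\u$ are bounded on compact time intervals.

\subsection{Reformulation and local theory}
Let $q=G/\rho$, $\m=\rho\u$ and $H_q=\La+q$. Then \eqref{eq:rho}--\eqref{eq:G} give
\begin{equation}\label{eq:par}
\begin{gathered}
\pa_t\rho+\u\cdot\nabla\rho+\rho H_q\rho=0,\qquad \pa_t\m+\u\cdot\nabla\m+\rho H_q\m=0,\\
\pa_tq+\u\cdot\nabla q=2\rho^{-1}\det\nabla\u.
\end{gathered}
\end{equation}

We use the Schauder estimate of Mikulevi\v cius and Pragarauskas \cite{MP}. Let $\beta>0$, with $\beta$ and $\alpha+\beta$ not integers. If $a,F\in L^\infty(0,1;C^\beta)$ and $\inf a>0$, then $\pa_tf+a\La f=F$, $f(0)=0$ has a unique solution in $L^\infty(0,1;C^{\alpha+\beta})$, and
\begin{equation}\label{eq:schauder}
\sup_t\|f\|_{C^{\alpha+\beta}}\le C\sup_t\|F\|_{C^\beta}.
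\end{equation}
The constant depends on $a$ through its norm and its infimum. Terms of order zero and one with $C^\beta$ coefficients may be added. The statement in \cite{MP} is for $\beta\le1$, and the general case follows by differentiation.

\begin{proposition}[Local theory]\label{prop:local}
Data with bounded derivatives of all orders $k\geq 0$ and $\inf\rho_0>0$ generate a unique local smooth solution, which depends continuously on the data. It can be continued as long as $1/\rho$ and the $C^k$ norms stay bounded.
\end{proposition}
\begin{proof}
Solve \eqref{eq:par} by iteration for $(\rho,\m,q)\in C^{\alpha+\beta}\times C^{\alpha+\beta}\times C^\beta$. The coefficients and the lower order terms involve only the $C^{\beta+1}$ norm of $(\rho,\m)$ and the $C^\beta$ norm of $q$. As $\alpha>1$, their increments in time gain a power of $t$ by interpolation. So for a short time the iterates are bounded at the level $\beta=\frac32$ and contract at the level $\beta=\frac12$. Higher regularity persists, since $(\rho,\m)\in C^{\beta+1}$ gives $q\in C^\beta$ and then $(\rho,\m)\in C^{\alpha+\beta}$.

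Equation \eqref{eq:u} follows from \eqref{eq:par}. With $E=\dv\u-H_q\rho$, one also finds $\pa_t\rho+\dv(\rho\u)=\rho E$ and $\pa_tE+\dv(E\u)+H_q(\rho E)=0$. Hence $\rho E$ solves a linear equation covered by \eqref{eq:schauder}, with zero data. So $E=0$, which gives \eqref{eq:rho}.
\end{proof}

\subsection{Flows with swirl}
Write $r=|x|$. A radial scalar function has \emph{type} $0$. A vector field $f(r)x/r$ has \emph{type} $1$, and we identify it with its profile $f$. Regularity and $\La$ always refer to the vector field. Both types are preserved by $\La$. We set $\pi_0f=f(0)$ for type $0$ and $\pi_1f=\pa_rf(0)$ for type $1$.

We consider radial densities and velocities $\u=v\,x/r+w\,x^\perp/r$. This symmetry is preserved by uniqueness. The functions $v$, $w$, $h=\rho v$ and $p=\rho w$ have type $1$, and
\begin{align}
&H_q\rho=\dv v,\qquad \pa_t\rho=-\dv h,\qquad \pa_tq=-v\pa_rq+\frac{\pa_r(w^2+v^2)}{r\rho},\label{eq:sw1}\\
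&\frac{\pa_tp+v\pa_rp}\rho+H_qp=-\frac{vw}r,\qquad \frac{\pa_th+v\pa_rh}\rho+H_qh=\frac{w^2}r.\label{eq:sw2}
\end{align}

For a function of type $1$,
\begin{equation}\label{eq:type1}
\La f(r)=c_{2,\alpha}\,\mathrm{p.v.}\!\int\frac{f(r)-f(|z|)z_1/|z|}{|re_1-z|^{2+\alpha}}\,dz.
\end{equation}
Pairing $z$ with $(-z_1,z_2)$ yields a maximum principle: if $f\ge0$ and $f(r_0)=0$ at some $r_0>0$, then $\La f(r_0)\le0$.

\subsection{Weighted spaces}
Let $\jy$ be smooth, positive, radial, and equal to $|y|$ for $|y|\ge1$. The space $C^\beta_a$ has the norm
\[\|f\|_{\beta,a}=\sup_y\jy^{-a}\big\|f(y+\tfrac12\jy\,\cdot\,)\big\|_{C^\beta(B_1)},\]
and $C^\infty_a=\bigcap_\beta C^\beta_a$. Continuity with respect to a varying weight is understood after multiplication by $\jy^{-a}$. Weights add under products. For $f$ of type $1$ we have $f/r=\int_0^1t(\dv f)(ty)\,dt$, so division by $r$ costs the same as a derivative. Splitting the singular integral at distance $\jy/4$ shows that $\La$ maps $C^{\beta+2}_a$ to $C^\beta_{a-\alpha}$ for $-2<a<\alpha$.

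Put $\eta=2-\alpha$. The next lemma makes the limit $\alpha\to2$ a regular perturbation.

\begin{lemma}\label{lem:eta}
Let $\beta\in\frac12+\{0,1,2,\dots\}$, $-2<a<0$ and $0\le\eta\le\frac18$. The operator $\Lambda^\eta:C^\beta_a\to C^{\beta-1/4}_{a-\eta}$ is bounded, and is norm continuous in $(\eta,a)$, with $\Lambda^0=\mathrm{Id}$. If $0<a<\alpha$, $f\in C^{9/4}_a$ and $F\in C^{1/2}_{a-\alpha}$, then $\La f=F$ if and only if $-\Delta f=\Lambda^\eta F$.
\end{lemma}
\begin{proof}
Rescale a ball in the definition of the norm to unit size. Split the integral for $\Lambda^\eta f$ with a smooth cutoff in the increment $z$. In the near part use $\|f-f(\cdot+z)\|_{C^{\beta-1/4}}\lesssim|z|^{1/4}\|f\|_{C^\beta}$. In the far part, the integral of $f(y+z)$ converges uniformly because $-2<a<0$. Both terms are continuous in the parameters and carry the factor $c_{2,\eta}=\frac\eta{2\pi}(1+o(1))$. The remaining term is $f(y)$ times a constant which tends to $1$ as $\eta\to0$.

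The identity $\Lambda^\eta\La f=-\Delta f$ follows by approximating $f$ with compactly supported functions in a slightly larger weight. Finally, $\Lambda^\eta$ is injective on decaying functions by the maximum principle.
\end{proof}

\section{A self-similar profile}\label{sec:profile}
We drop all inertial terms in \eqref{eq:sw1}--\eqref{eq:sw2} except the centrifugal force. This leaves the balanced system
\begin{equation}\label{eq:bal}
H_q\rho=H_qp=0,\quad H_qh=\frac{w^2}r,\quad \pa_t\rho=-\dv h,\quad \pa_tq=-v\pa_rq+\frac{\pa_r(w^2)}{r\rho}.
\end{equation}

On functions of type $j$ one has the classical formula $\La r^a=-\mathcal M_j(a)r^{a-\alpha}$, where
\[\mathcal M_j(a)=-2^\alpha\frac{\Gamma(\frac{j+a+2}2)\Gamma(\frac{j-a+\alpha}2)}{\Gamma(\frac{j-a}2)\Gamma(\frac{j+a+2-\alpha}2)}.\]
At $\alpha=2$ this is $a^2-j^2$. For $\gamma\in[1,\frac43]$ and $\alpha$ near $2$, define $\lambda$ as the root of $\mathcal M_1(\gamma+\lambda)=\mathcal M_0(\gamma)$ near $\sqrt{1+\gamma^2}-\gamma$. Set
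\[\mu=2\lambda-1+\alpha-\gamma,\qquad\kappa=1-\mu,\qquad\omega=\mu-\lambda,\]
so that
\begin{equation}\label{eq:exp}
\alpha-\gamma=\kappa+2\omega,\qquad 1-\lambda=\kappa+\omega.
\end{equation}
We look for solutions of \eqref{eq:bal} of the form $f=\ell^{a_f}F(y)$, with $y=x/\ell$ and $\dot\ell=-\ell^\mu$, according to the table
\[\begin{array}{c|cccccc}
f&q&\rho&p&h&w&v\\\hline
F&Q&R&P&J&W&V\\
a_f&-\alpha&\gamma&\gamma+\lambda&\gamma+\mu&\lambda&\mu
\end{array}\]
Then $\pa_tf=\ell^{a_f-\kappa}\D F$, where $\D F=y\cdot\nabla F-a_fF$. In the variable $y$ we write $r=|y|$.

\begin{theorem}\label{thm:profile}
For every $\alpha<2$ close to $2$ there are $\gamma\in(1,\frac43)$ with $0<\omega<\min\{\kappa,\lambda\}$ and a solution of \eqref{eq:bal} of this form, such that $R(0)=P'(0)=1$, $R\approx\jy^\gamma$, $W\approx r\jy^{\lambda-1}$, and
\begin{equation}\label{eq:frozen}
F\in C^\infty_{a_f},\qquad \D F\in C^\infty_{a_f-\kappa}\qquad\text{for every profile }F.
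\end{equation}
\end{theorem}

Let $M=\int_0^rR\,t\,dt$ and $\Psi=\int_0^rQR\,t\,dt$. Put $\varpi=\frac{2+\gamma-\alpha}{2+\gamma}\in(0,1)$ and $H=H_Q$. We will solve
\begin{equation}\label{eq:prof}
HR=0,\qquad HP=0,\qquad Q=\varpi\frac\Psi M+\frac{W^2}{(2+\gamma)M},\qquad R(0)=P'(0)=1,
\end{equation}
with $W=P/R$, and then define $V=(2+\gamma)M/(rR)-r$ and $J=RV$. Differentiation gives
\begin{equation}\label{eq:DRQ}
\D R=-\dv J,\qquad \D Q=-VQ'+\frac{(W^2)'}{rR},\qquad J'(0)=\frac\gamma2 .
\end{equation}
Regard radial functions as functions of $M$. For given $R$, the locally bounded solution of $Q=\varpi\Psi/M+\phi$ is
\begin{equation}\label{eq:volt}
Q(M)=\phi(M)+\varpi\int_0^1\phi(tM)t^{-\varpi}dt.
\end{equation}
The map $y\mapsto\sqrt{2M}\,y/r$ is a diffeomorphism as regular as $R$. Hence $Q$ is as regular as $R$ and $\phi$. Alternating this observation with elliptic regularity shows that the solutions of \eqref{eq:prof} found below are smooth, with weighted bounds of all orders.

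\subsection{The case $\alpha=2$}
Here $\kappa=\gamma-2\lambda$ and $\omega=1+\lambda-\gamma<\lambda$. We have $0<\omega<\kappa$ exactly for
\[\gamma_-<\gamma<\tfrac43,\qquad\gamma_-=\tfrac{5+3\sqrt{17}}{16}=1.085\ldots\]
At $\gamma_-$ we have $\omega=\kappa$, and at $\frac43$ we have $\omega=0$. On the closed interval, $\frac13\le\lambda<0.391$, $\kappa>0.3$ and $\gamma+\mu<1.79$.

Problem \eqref{eq:prof} is now an ODE. On a short interval $[0,r_0]$, the first two equations determine $R$ and $P$ from $Q$. The third is a fixed point equation for $Q\in C^0$ near $Q=1$, with Lipschitz constant $\varpi+O(r_0^2)<1$. This gives a unique local solution. In the variable $\tau=\log r$, the functions
\[z_1=\frac{rR'}R,\qquad z_2=\frac{r^2R}M,\qquad z_3=\frac{rW'}W,\qquad Z=\frac{W^2}{(2+\gamma)R}\]
start from $(0,2,1,0)$ at $\tau=-\infty$. Since $\Psi=rR'$, they satisfy
\begin{equation}\label{eq:ode}
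\begin{aligned}
\dot z_1&=-z_1^2+z_2(\varpi z_1+Z),&\qquad \dot z_2&=z_2(2+z_1-z_2),\\
\dot z_3&=1-z_3^2-2z_1z_3,& \dot Z&=(2z_3-z_1)Z.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:ode}
For $\gamma\in[\gamma_-,\frac43]$, this orbit is global and converges to $(\gamma,2+\gamma,\lambda,0)$. The linearization at that point has eigenvalues $-\kappa$, $\lambda-1$, and two real eigenvalues less than $-2$.
\end{lemma}
\begin{proof}
We have $z_1>0$, $z_2>2$, $0<z_3\le1$ and $\dot Z\le2Z$. Let $\bar z$ be the running maximum of $z_1$. Then $z_2\le2+\bar z$. Since $\varpi<1$, the first equation gives $\bar z\lesssim1+\max Z$. So the orbit is global.

With $Z=0$, the first two equations form a cooperative system. Its orbit from $(c,2+c)$, $0<c<\gamma$, increases to the equilibrium $(\gamma,2+\gamma)$. By comparison, $\liminf z_1\ge\gamma$. Therefore $\limsup z_3\le\lambda$, and $Z\to0$ because $2\lambda<\gamma$. Now $z_1$ is bounded, and $L=\limsup z_1$ satisfies $L^2\le\varpi(2+L)L$. This means $L\le\gamma$. So $z_1\to\gamma$, and the limits of $z_2,z_3$ follow.

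The Jacobian is block triangular. The $(z_1,z_2)$ block has trace $-2-2\gamma$ and determinant $2\gamma$, hence eigenvalues $-1-\gamma\pm\sqrt{1+\gamma^2}$. The other two are $-2\sqrt{1+\gamma^2}$ and $-\kappa$.
\end{proof}

For $\gamma<\frac43$ we have $\kappa<1-\lambda$. Thus $R/r^\gamma$, $W/r^\lambda$ and $r^2Q$ converge to positive limits at the rate $r^{-\kappa}$.

\subsection{Perturbation to $\alpha<2$}
Fix a compact interval $I\subset(\gamma_-,\frac43)$. Choose $\delta\in(0,\frac1{20})$ so small that
\begin{equation}\label{eq:delta}
\delta\le\omega,\qquad\omega+3\delta\le\min\{\kappa,\lambda\}
\end{equation}
for all $\gamma\in I$ and $\alpha$ near $2$. Let $\kappa'=\kappa-\frac1{20}$.

\begin{lemma}\label{lem:ift}
For $\gamma\in I$ and $\alpha\le2$ close to $2$, problem \eqref{eq:prof} has a solution
\[R=c_R\jy^\gamma+R_1,\qquad P=c_Pr\jy^{\gamma+\lambda-1}+P_1,\qquad Q=\mathcal M_0(\gamma)\jy^{-\alpha}+Q_1,\]
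with $R_1\in C^{13/4}_{\gamma-\kappa'}$, $P_1\in C^{13/4}_{\gamma+\lambda-\kappa'}$ and $Q_1\in C^{3/2}_{-\alpha-\kappa'}$. The unknowns $(c_R,c_P,R_1,P_1,Q_1)$ are continuous in $(\alpha,\gamma)$. Moreover $R\approx\jy^\gamma$ and $W\approx r\jy^{\lambda-1}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:eta}, we need a zero of the map
\[\Big(\Delta R-\Lambda^\eta(QR),\ \ \Delta P-\Lambda^\eta(QP),\ \ Q-\varpi\frac\Psi M-\frac{W^2}{(2+\gamma)M},\ \ R(0)-1,\ \ P'(0)-1\Big).\]
The leading powers cancel in the first two components by the choice of $\lambda$. Here we use that the leading terms of $QR$ and $QP$ differ from exact powers by compactly supported integrable functions. They cancel in the third component by the choice of $\varpi$, since $W^2/M$ has weight $-\alpha-\kappa$. So the map takes values in
\[C^{5/4}_{\gamma-2-\kappa'}\times C^{5/4}_{\gamma+\lambda-2-\kappa'}\times C^{3/2}_{-\alpha-\kappa'}\times\R^2.\]
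It is $C^1$ in the unknowns. The map and its derivative are continuous in $(\alpha,\gamma)$.

We claim that the derivative is invertible at the solution for $\alpha=2$. Given any right hand side, the linearized problem has a unique solution near $r=0$, by the contraction argument above. It has the required regularity by \eqref{eq:volt} and Schauder estimates, and it extends to all $r$ as a solution of a linear ODE.

For large $\tau$, let $\mathbf a$ be the variation of $(\log R,\log W)$, and $\mathbf z$ that of $(z_1,z_2,z_3)$. Then
\[|\dot{\mathbf a}|\le|\mathbf z|,\qquad \dot{\mathbf z}=\mathbf L\mathbf z+O(e^{-\kappa\tau})(|\mathbf a|+|\mathbf z|)+O(e^{-\kappa'\tau}),\]
where the eigenvalues of $\mathbf L$ are at most $\lambda-1<-\kappa$. Gronwall's inequality shows that $(\mathbf a,\mathbf z)$ is bounded. Then $\mathbf z=O(e^{-\kappa'\tau})$, and $\mathbf a$ converges at the same rate. So the solution lies in the stated space, which proves the claim. The implicit function theorem, applied uniformly on $I$, finishes the proof.
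\end{proof}

Put $(K_0,\gamma_0)=(R,\gamma)$ and $(K_1,\gamma_1)=(P,\gamma+\lambda)$.

\begin{lemma}[Inverses of $H$]\label{lem:inv}
Let $\gamma\in I$, let $\alpha\le2$ be close to $2$, and let $\beta\in\{\frac12,\frac32,\dots\}$. Let $F\in C^\beta_{a-\alpha}$ have type $j$. Consider solutions $f\in C^{\beta+7/4}_a$ of type $j$ of $Hf=F$.
\begin{enumerate}
\item[(i)] If $\frac12\le a\le\gamma_j-\delta$, there is exactly one. We denote it by $SF$.
\item[(ii)] If $\gamma_j+\delta\le a\le1.9$, there is exactly one with $\pi_jf=0$. We denote it by $S^+F$. Every solution equals $(\pi_jf)K_j+S^+F$.
\end{enumerate}
Both operators are bounded. For $\beta\le\frac32$ they are norm continuous in $(\alpha,\gamma,a)$.
\end{lemma}
\begin{proof}
At $\alpha=2$ the equation reads $(rK_j^2(f/K_j)')'=-rK_jF$. The regular homogeneous solutions are the multiples of $K_j$. With $k(t)=(tK_j(t)^2)^{-1}\int_0^tK_jF\,r\,dr$, the solutions are $SF=K_j\int_r^\infty k$ and $S^+F=-K_j\int_0^rk$. Since $k=O(t^{a-\gamma_j-1})$ at infinity, they have weight $a$. Schauder estimates give the H\"older bounds.

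For $\alpha<2$, write the equation as $-\Delta f+\Lambda^\eta(Qf)=\Lambda^\eta F$. By Lemmas \ref{lem:eta} and \ref{lem:ift}, the operator on the left is a small perturbation of the one at $\alpha=2$. This settles $\beta\le\frac32$. Higher regularity follows by iteration.
\end{proof}

\begin{lemma}\label{lem:match}
The profiles solve \eqref{eq:bal}, and \eqref{eq:frozen} holds except possibly for $\D J$ and $\D V$. There is a continuous function $\mathcal C(\alpha,\gamma)$ such that
\[\D J-\mathcal C(\alpha,\gamma)P\in C^\infty_{\gamma+\mu-\kappa}.\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:ift}, $J$ has weight $\gamma+1-\kappa'=\gamma+\mu+\frac1{20}<1.9$. Apply $\D$ to $HR=0$ and use \eqref{eq:DRQ}. We get $\dv(HJ-W^2/r)=0$, hence $HJ=W^2/r$. As $W^2/r$ has weight $\gamma+\mu-\alpha$, Lemma \ref{lem:inv}(ii) yields
\[J=\tfrac\gamma2P+S^+(W^2/r)\in C^\infty_{\gamma+\mu}.\]
Now \eqref{eq:DRQ} gives \eqref{eq:frozen} for $\D R$ and $\D Q$. Next, $H\D P=-P\D Q$, and $\D P$ has weight $\gamma+\lambda-\kappa'$. So $\D P=-S(P\D Q)$, which gives \eqref{eq:frozen} for $\D P$ and $\D W$. Finally,
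\[H\D J=F:=2W\D W/r-J\D Q\in C^\infty_{\gamma+\mu-\kappa-\alpha},\]
and $\gamma+\mu-\kappa\le\gamma_1-\delta$ by \eqref{eq:delta}. Therefore $\D J-SF=\mathcal CP$, with $\mathcal C=\pi_1(\D J-SF)$. All these formulas are continuous in $(\alpha,\gamma)$.
\end{proof}

\subsection{The choice of $\gamma$}
It remains to make $\mathcal C$ vanish.

\begin{lemma}\label{lem:sign}
$\mathcal C(2,\gamma)$ is negative for $\gamma$ near $\frac43$, and tends to $+\infty$ as $\gamma\downarrow\gamma_-$.
\end{lemma}
\begin{proof}
Let $K=-r(V/W)'$. The equations $HP=0$ and $HJ=W^2/r$ give $R^2W^2K=\int_0^rRW^3dr>0$. So $z_4=KR/(rW)$ satisfies
\[\dot z_4=1-(1+z_1+3z_3)z_4,\qquad \dot K=(\omega+\Theta)K,\qquad\Theta:=\frac1{z_4}-2(z_1+z_3)-\omega.\]
We append $z_4$ to \eqref{eq:ode}. It converges to $1/\Sigma$, where $\Sigma=1+\gamma+3\lambda$, and it adds the eigenvalue $-\Sigma<-2$. The function $\Theta$ vanishes at the equilibrium. The equilibrium is a sink for all $\gamma\in[\gamma_-,\frac43]$, so the expansions below are locally uniform in $\gamma$.

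Write $J=(V/W)P$. Then $\D J/P=(r\pa_r-\omega)(V/W)+O(r^{\omega-\kappa})$. Letting $r\to\infty$, we obtain
\begin{equation}\label{eq:C}
\mathcal C(2,\gamma)=-\frac{\omega\gamma}2-\int_{-\infty}^\infty K\Theta\,d\tau.
\end{equation}

Near $\gamma=\frac43$, both $\kappa$ and $1-\lambda$ are close to $\frac23$. So $\Theta=O(e^{-\tau/2})$ and $K=O(e^{\omega\tau})$ as $\tau\to\infty$, and \eqref{eq:C} is continuous up to the endpoint. There $\omega=0$, and its value is $-K(\infty)$. This is negative, because $\dot K/K=\Theta$ is integrable at $+\infty$.

Near $\gamma_-$, we have $1-\lambda>\frac32\kappa$. So the deviation of $z_i$ from its limit is $e_iZ+O(e^{-3\kappa\tau/2})$, where $(e_1,\dots,e_4,1)$ is the eigenvector for $-\kappa$. The linearized equations give
\[\big[(\gamma-\kappa)(2+\gamma-\kappa)-\gamma^2\big]e_1=(2+\gamma)(2+\gamma-\kappa),\qquad e_3=-\frac{2\lambda e_1}{2\lambda+2\gamma-\kappa}.\]
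The bracket is the determinant of $\kappa\,\mathrm{Id}$ plus the $(z_1,z_2)$ block. It is positive, since both eigenvalues of that block are below $-\kappa$. Thus $e_1>0>e_3$. With $\theta=\Sigma/(\Sigma-\kappa)\in(1,2)$, the equation for $z_4$ gives $-\Sigma^2e_4=\theta(e_1+3e_3)$. Hence
\[\Theta=\big[(\theta-2)e_1+(3\theta-2)e_3\big]Z+O(e^{-3\kappa\tau/2}),\]
and the coefficient of $Z$ is negative. Both $Ze^{\kappa\tau}$ and $Ke^{-\omega\tau}$ converge to positive limits, uniformly near $\gamma_-$. We conclude that $\mathcal C(2,\gamma)\ge c(\kappa-\omega)^{-1}-C\to+\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
Choose $I$ so that $\mathcal C(2,\cdot)$ has opposite signs at its endpoints. The same holds for $\mathcal C(\alpha,\cdot)$ when $\alpha$ is close to $2$. Take $\gamma\in I$ with $\mathcal C(\alpha,\gamma)=0$, and apply Lemma \ref{lem:match}.
\end{proof}

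\section{Apriori estimates}\label{sec:est}
From now on, $\alpha<2$ and the profile are fixed. Put
\[\nu=\omega+2\delta<\min\{\kappa,\lambda\},\qquad\sigma=\omega\delta/4.\]
Let $\ell=(\kappa(T-t))^{1/\kappa}$, where $T$, and hence $\ell_0=\ell(0)$, is small. We write $f_*=\ell^{a_f}F(x/\ell)$ for the solution of \eqref{eq:bal}. The local length scale is
\[d=d(x,t)=\min\{1,\ell+|x|\}.\]
Let $|f|_{\beta,a}$ be defined like $\|f\|_{\beta,a}$, with $(x,d)$ in place of $(y,\jy)$. By \eqref{eq:frozen}, $|\nabla^k\pa_tf_*|\lesssim d^{a_f-\kappa-k}$ for $|x|\le2$.

\subsection{The initial data}
Let $\Y$ be a finite dimensional space of vectors $\xi=(g,A_\rho,A_p,A_h)$, where $g\in C_c^\infty$ is radial and $A_\rho,A_p,A_h\in\R$. It will be chosen in Section \ref{sec:blowup}. For $\xi\in\Y$ with $|\xi|\lesssim\ell_0^\sigma$, solve
\begin{gather*}
R_\xi=(1+A_\rho)R-S^+(gR_\xi),\qquad P_\xi=(1+A_p)P-S^+(gP_\xi),\\
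J_\xi=(\tfrac\gamma2+A_h)P+S^+(W_\xi^2/r-gJ_\xi),\qquad W_\xi=P_\xi/R_\xi.
\end{gather*}
For compactly supported $F$, the function $S^+F=SF-(\pi_jSF)K_j$ has the weight of $K_j$. So Neumann series give solutions with $\|F_\xi-F\|_{\beta,a_f}\lesssim_\beta|\xi|$ for $F=R,P,J$. They satisfy the first three equations of \eqref{eq:bal}, with potential $Q_\xi=Q+g$.

Let $f_\xi=\ell_0^{a_f}F_\xi(x/\ell_0)$, and let $\u_\xi$ be the corresponding velocity. Fix a radial cutoff $\chi$, equal to $1$ on $B_1$ and supported in $B_2$. Our data are
\begin{equation}\label{eq:data}
\rho_0=\chi\rho_\xi+1-\chi,\qquad\u_0=\chi\u_\xi.
\end{equation}
We compare the solution with $\bar\rho=\chi\rho_*+1-\chi$ and $\bar\u=\chi\u_*$. Let $\bar p,\bar h$ be the associated momenta, and $\bar q=(\dv\bar\u-\La\bar\rho)/\bar\rho$. On $B_{1/2}$, the cutoffs change $\La\rho$, $\La p$ and $\La h$ by functions which are bounded in every $C^k$. By \eqref{eq:exp}, for $|x|\le2$,
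\begin{equation}\label{eq:qbar}
|\nabla^k(\bar q-q_*)|\lesssim d^{2\omega-\alpha-k},\qquad |\nabla^k(q(0)-q_\xi)|\lesssim d(x,0)^{2\omega-\alpha-k}.
\end{equation}

In what follows, $f$ ranges over $q,\rho,p,h$. We have $|\pa_t\bar f|\lesssim d^{a_f-\kappa}$ and $|f(0)-\bar f(0)|_{\beta,a_f}\lesssim_\beta\ell_0^\sigma$. We work on a time interval starting at $0$ on which the solution is smooth and
\begin{equation}\label{eq:B}
\tag{B}|f-\bar f|_{2,a_f}\le\delta_*,\qquad f=q,\rho,p,h.
\end{equation}
Here $\delta_*$ is small, so that $\rho\approx d^\gamma$, and $\ell_0$ is small depending on $\delta_*$. The constants below do not depend on $\delta_*$, $\ell_0$, $\xi$, or the time interval.

\subsection{Regularity in space}
\begin{proposition}\label{prop:reg}
Under \eqref{eq:B}, $|f|_{\beta,a_f}\le C_\beta$ for every $\beta$.
\end{proposition}
\begin{proof}
Suppose that the bound holds for $\rho,p,h$ with some $\beta\ge2$. We prove it for $q$ with $\beta-1$, and then for $\rho,p,h$ with $\beta+\frac12$.

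The label $\mathbf a=(2\int_0^r\rho\,t\,dt)^{1/2}x/r$ is constant along the flow of $v$. It satisfies $|\mathbf a|\approx rd^{\gamma/2}$ and $\pa_r|\mathbf a|\approx d^{\gamma/2}$. So $x\mapsto\mathbf a$ is a uniformly $C^\beta$ change of variables, from the scale $d$ to the scale
\[d^{1+\gamma/2}\approx\min\{1,\ell^{1+\gamma/2}+|\mathbf a|\}.\]
For fixed $\mathbf a$ this scale decreases in time. Hence H\"older bounds from an earlier time remain valid at the current scale. At fixed $\mathbf a$, the time derivative of $q$ is $2\rho^{-1}\det\nabla\u$, which is bounded in $|\cdot|_{\beta-1,-\alpha-\kappa}$. Since $dt=-\ell^{\kappa-1}d\ell$ and
\[\int_0^\infty\max\{\ell,d\}^{-\alpha-\kappa}\ell^{\kappa-1}d\ell\lesssim d^{-\alpha},\]
integration in time gives $|q|_{\beta-1,-\alpha}\lesssim1$.

For $f=\rho,p,h$, equations \eqref{eq:par} and \eqref{eq:sw2} read $\pa_tf+\rho\La f=F_f$. By \eqref{eq:exp}, $|F_f|_{\beta-1,a_f+\gamma-\alpha}\lesssim1$. Given a point $(x_0,t_0)$ with $d=d_0$, rescale space by $d_0$, time by $d_0^{\alpha-\gamma}$, and $f$ by $d_0^{a_f}$. Because $\alpha-\gamma>\kappa$, we have $d\approx d_0$ on a backward cylinder of unit size. So the rescaled equation is uniformly parabolic there. The rescaled $f$ is $O((1+|z|)^{a_f})$ on $\R^2$, with $a_f<\alpha$.

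Multiply by a cutoff for the cylinder, and subtract the initial value if the cylinder meets $t=0$. The commutator of the cutoff with $\La$ has order $\alpha-1<1$, and its tail converges. So it is bounded in $C^{\beta-1}$. Extending the coefficient outside the cylinder, we obtain a $C^{\beta+1/2}$ bound from \eqref{eq:schauder}.
\end{proof}

\subsection{An enhanced estimate on time derivatives}
Proposition \ref{prop:reg} and the equations give
\begin{equation}\label{eq:rough}
|\pa_tf|_{\beta,a_f-\kappa}\lesssim1\quad(f=q,\rho),\qquad |\pa_tf|_{\beta,a_f-\kappa-2\omega}\lesssim1\quad(f=p,h).
\end{equation}
The second bound is too weak to make inertia negligible. We improve it with a barrier.

\begin{lemma}\label{lem:barrier}
For $0<\theta<1$, the type $1$ function $B=RW^\theta$ satisfies $HB\ge c_\theta r^{-\alpha}B$ for $r>0$.
\end{lemma}
\begin{proof}
Fix $r_0>0$. Since $B=R^{1-\theta}P^\theta$, concavity gives
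\[\frac B{B(r_0)}\le(1-\theta)\frac R{R(r_0)}+\theta\frac P{P(r_0)},\]
with equality at $r_0$. We apply the maximum principle for type $1$. We know that $HP=0$. When $R$ is regarded as a function of type $1$, formula \eqref{eq:type1} shows that $HR(r_0)$ equals its type $0$ value, which is zero, plus
\[c_{2,\alpha}\int\frac{(1-z_1/|z|)R(|z|)}{|r_0e_1-z|^{2+\alpha}}\,dz\gtrsim r_0^{-\alpha}R(r_0).\qedhere\]
\end{proof}

\begin{proposition}\label{prop:time}
Under \eqref{eq:B}, $|\pa_tf|\lesssim\ell^{\nu-\kappa}d^{a_f-\nu}$ for $f=q,\rho,p,h$.
\end{proposition}
\begin{proof}
For $q$ and $\rho$ this follows from \eqref{eq:rough}. Let $\mathcal P=\rho^{-1}(\pa_t+v\pa_r)+H_q$. Differentiate \eqref{eq:sw2} in time, and substitute $v_t=(h_t-v\rho_t)/\rho$ and $w_t=(p_t-w\rho_t)/\rho$. Functions of type $1$ vanish at the origin. So for $r\le1$,
\begin{equation}\label{eq:Pt}
\begin{aligned}
|\mathcal Pp_t|&\lesssim d^{-\alpha}\big(d^{2\omega}|p_t|+d^\omega|h_t|+rd^{a_p-\kappa-1}\big),\\
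|\mathcal Ph_t|&\lesssim d^{-\alpha}\big(d^{2\omega}|h_t|+d^\omega|p_t|+rd^{a_h-\kappa-1}\big).
\end{aligned}
\end{equation}
The exponents $\theta_p=(\lambda-\nu)/\lambda$ and $\theta_h=(\mu-\nu)/\lambda$ lie in $(0,1)$. For $f=p,h$ define
\[B_f=\ell^{\nu-\kappa}\rho_*w_*^{\theta_f},\qquad\text{so that}\quad B_f\approx\ell^{\nu-\kappa}d^{a_f-\nu}(r/d)^{\theta_f}\quad\text{for }r\le1.\]
The factor $\ell^{\nu-\kappa}$ increases in time. The logarithmic derivative of $\rho_*w_*^{\theta_f}$ along $\pa_t+v\pa_r$ is $O(d^{-\kappa})$. With Lemma \ref{lem:barrier}, \eqref{eq:B} and \eqref{eq:qbar}, we get
\[\mathcal PB_f\ge\big(2cr^{-\alpha}-C(\delta_*+d^{2\omega})d^{-\alpha}\big)B_f\ge cr^{-\alpha}B_f\qquad\text{where }d\le d_*,\]
for a small constant $d_*$.

We claim that $|p_t|<L_pB_p$ and $|h_t|<L_hB_h$ for $r>0$, with suitable constants. At $t=0$, the leading terms in \eqref{eq:sw2} cancel by the construction of the data. By \eqref{eq:qbar}, what remains is $|f_t|\lesssim rd^{a_f-\kappa-1}\lesssim B_f$ for $r\le1$. Where $d\ge d_*$, the claim holds at all times if $\ell_0$ is small: there $f_t$ is bounded by \eqref{eq:rough}, while $B_f\gtrsim\ell_0^{\nu-\kappa}$. Also $f_t/B_f\to0$ as $r\to0$.

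So a first violation occurs at a point with $t>0$, $r>0$ and $d<d_*$. At this point the maximum principle gives $L_f\mathcal PB_f\le|\mathcal Pf_t|$. Note that $B_h/B_p\approx d^\omega(r/d)^{\omega/\lambda}$ and $\omega/\lambda<\alpha$. Then \eqref{eq:Pt} yields
\[cL_p\le C\big(d_*^{2\omega}(L_p+L_h)+1\big)\quad\text{if }f=p,\qquad cL_h\le C\big(d_*^{2\omega}L_h+L_p+1\big)\quad\text{if }f=h.\]
Both are impossible if we choose first $L_h/L_p$ large, then $d_*$ small, and then $L_p$ large. This proves the claim, and the proposition for $r\le1$. For $r\ge1$ we use \eqref{eq:rough}.
\end{proof}

\section{Singularity formation}\label{sec:blowup}
We pass to the variables $y=x/\ell$ and $s=-\log\ell$, with $s_0=-\log\ell_0$. We keep the letter $f$ for $\ell^{-a_f}f(\ell y,t)$. The rescaled time derivative is $\D f=\pa_sf+y\cdot\nabla f-a_ff$. Like $\pa_t$, it obeys the Leibniz rule, commutes with $\La$, and annihilates functions of $x$. With $\eps=e^{-2\omega s}$, the system \eqref{eq:sw1}--\eqref{eq:sw2} becomes
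\begin{gather}
H_q\rho=-\eps E_\rho,\qquad H_qp=-\eps E_p,\qquad H_qh=\frac{w^2}r-\eps E_h,\label{eq:ss1}\\
\D\rho=-\dv h,\qquad\D q=-v\pa_rq+\frac{\pa_r(w^2+\eps v^2)}{r\rho},\label{eq:ss2}
\end{gather}
where $E_\rho=-\dv v$, $E_p=(\D p+v\pa_rp)/\rho+vw/r$ and $E_h=(\D h+v\pa_rh)/\rho$.

Up to small errors, \eqref{eq:ss1} determines the solution from $q$ and three numbers. We therefore follow the state
\[X=(g,A_\rho,A_p,A_h):=\big(\chi(x)(q-Q),\ \pi_0\rho-1,\ \pi_1p-1,\ \pi_1h-\tfrac\gamma2\big).\]
It belongs to the space $\X$, the product of $\R^3$ with the closure of the radial $C^\infty_c$ functions in $C^{3/2}_{2\sigma-\alpha}$.

\subsection{The linearized dynamics}
For $U=(q,\rho,p,h)$, set
\[[U]_c=\|q\|_{3/2,c-\alpha}+\sum_{f=\rho,p,h}\|f\|_{13/4,a_f+c},\qquad [U]_\sharp=\sum_{f=q,\rho,p,h}\|f\|_{3/2,a_f-\nu+\delta}.\]
Let $U_*=(Q,R,P,J)$, and suppose that $[U-U_*]_0$ is small. A Neumann series gives an inverse $S_q$ of $H_q$ in the range of Lemma \ref{lem:inv}(i). That range contains $a_f-\nu$ and $a_f-\nu+\delta$ for $f=p,h$, because $\nu=\omega+2\delta$. With $w=p/\rho$ and $v=h/\rho$, define $\N(U)$ by
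\begin{align*}
\N_q&=-v\pa_rq+\frac{\pa_r(w^2)}{r\rho},&\N_\rho&=-\dv h,\\
\N_p&=-S_q(p\N_q),&\N_h&=S_q\Big(\frac{2w(\N_p-w\N_\rho)}{r\rho}-h\N_q\Big).
\end{align*}
The proof of Lemma \ref{lem:match} shows that $\N(U_*)=\D U_*$. This is where $\mathcal C=0$ is used.

Let $\N'$ be the derivative of $\N$ at $U_*$. In each quadratic term we place the extra weight $\delta$ on one factor. In the product of the variations of $v$ and $\pa_rq$, we place it on the first. This gives
\begin{equation}\label{eq:quad}
\big[\N(U_*+U')-\N(U_*)-\N'U'\big]_\sharp\lesssim\big([U']_0+\|q'\|_{5/2,-\alpha}\big)[U']_\delta,
\end{equation}
where $q'$ is the first component of $U'$.

For $X\in\X$, define $U_X=(g,\rho_X,p_X,h_X)$ by linearizing \eqref{eq:ss1} with $\eps=0$:
\begin{gather*}
\rho_X=A_\rho R-S^+(gR),\qquad p_X=A_pP-S^+(gP),\\
h_X=A_hP+S^+(2Ww_X/r-gJ),\qquad w_X=(p_X-W\rho_X)/R.
\end{gather*}
By Lemma \ref{lem:inv}(ii), $[U_X]_\delta\lesssim\|X\|$. The linearized evolution is $\pa_sX=\A X$, that is,
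\begin{align*}
\pa_sg&=-y\cdot\nabla g-\alpha g+\N_q'U_X,&\pa_sA_\rho&=\gamma A_\rho+\pi_0\N'_\rho U_X,\\
\pa_sA_p&=(a_p-1)A_p+\pi_1\N'_pU_X,&\pa_sA_h&=(a_h-1)A_h+\pi_1\N'_hU_X.
\end{align*}

\begin{lemma}\label{lem:spec}
$\A$ generates a strongly continuous semigroup on $\X$. The essential spectral radius of $e^{\A}$ is at most $e^{-2\sigma}$.
\end{lemma}
\begin{proof}
Consider $\A_0g=-(r+V)\pa_rg-\alpha g$. Since $(r+V)M'=(2+\gamma)M$, in the coordinate $\mathbf a=\sqrt{2M}\,y/r$ it generates
\[g\mapsto e^{-\alpha s}g\big(e^{-(1+\gamma/2)s}\mathbf a\big).\]
This change of coordinates preserves the weighted H\"older spaces, with $\langle\mathbf a\rangle\approx\jy^{1+\gamma/2}$. So $\|e^{s\A_0}\|\lesssim e^{-\alpha s}e^{(\alpha-2\sigma)s}=e^{-2\sigma s}$.

The rest of the first equation is $\N_q'U_X+V\pa_rg$. It maps $\X$ boundedly into $C^{9/4}_{\delta-\kappa-\alpha}$, which embeds compactly into the first factor of $\X$. The other three right hand sides are bounded functionals on $\X$, by Lemma \ref{lem:inv}(i) with $\beta=\frac12$. Hence $\A$ is a compact perturbation of $\A_0\oplus(-\mathrm{Id})$. By Duhamel's formula, the two semigroups differ by compact operators.
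\end{proof}

\subsection{Removing the inertial terms}
\begin{proposition}\label{prop:red}
Let $s_0\le s_1\le s\le s_1+1$, and suppose that \eqref{eq:B} holds up to time $s$. Then
\begin{equation}\label{eq:step}
\big\|X(s)-e^{(s-s_1)\A}X(s_1)\big\|\lesssim\delta_*^{1/2}\|X(s_1)\|+e^{-2\sigma s_1}.
\end{equation}
Moreover, for $|y|\le e^{\omega s_1}$,
\begin{equation}\label{eq:inner}
|f-F|\lesssim\big(\|X(s)\|+e^{-2\sigma s}\big)\jy^{a_f+\delta}.
\end{equation}
\end{proposition}
\begin{proof}
Let $Y=e^{\omega s_1}$. Then $\eps\le Y^{-2}$ and $Y^{-\delta/2}=e^{-2\sigma s_1}$.

\emph{Step 1: localization.} Let $\zeta=\chi(e^{s_1}x/Y)$. It is a cutoff at $|y|\approx Y$, and $\D\zeta=0$. Put $f^\flat=F+\zeta(f-F)$, $w^\flat=p^\flat/\rho^\flat$ and $H^\flat=H_{q^\flat}$. By \eqref{eq:B}, \eqref{eq:qbar}, Proposition \ref{prop:reg} and interpolation,
\begin{equation}\label{eq:small}
\|f^\flat-F\|_{4,a_f}\lesssim\delta_*^{1/2},\qquad\|g-(q^\flat-Q)\|_{4,\delta-\alpha}\lesssim Y^{-\delta}.
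\end{equation}
Proposition \ref{prop:time} gives $|\D f|\lesssim\jy^{a_f-\nu}$ on $\R^2$ for $f=p,h$. Interpolating with \eqref{eq:rough} at a very high order, we obtain
\begin{equation}\label{eq:Df}
|\nabla^k\D f|\lesssim Y^{\delta/2}\jy^{a_f-\nu-k}\qquad\text{for }k\le4,\ |y|\le100Y.
\end{equation}
Since $\alpha-\gamma+\delta/2<1$, it follows that
\begin{equation}\label{eq:E}
\|\eps\zeta E_f\|_{3/2,a_f-\nu-\alpha}\lesssim Y^{-1},\qquad f=\rho,p,h.
\end{equation}

We have the identity
\[H^\flat f^\flat=\zeta H_qf+(1-\zeta)HF+[\La,\zeta](f-F)-\zeta(1-\zeta)(q-Q)(f-F).\]
Therefore
\begin{equation}\label{eq:flat}
H^\flat\rho^\flat=T_\rho-\eps\zeta E_\rho,\quad H^\flat p^\flat=T_p-\eps\zeta E_p,\quad H^\flat h^\flat=\frac{(w^\flat)^2}r+T_h-\eps\zeta E_h.
\end{equation}
Here $T_f$ is the commutator plus products supported where $|y|\approx Y$.

Suppose that $|\phi|\le\jy^a$ with $0\le a<\alpha$, with the corresponding bounds on derivatives for $|y|\le100Y$. Then $[\La,\zeta]\phi=O((Y+|y|)^{a-\alpha})$, with the corresponding bounds on derivatives. Indeed, for $|y|\le Y/2$ the commutator equals $-\La((1-\zeta)\phi)$, which is a nonsingular integral. We apply this to $f-F$ and to $\D(f-F)$, using \eqref{eq:frozen} and \eqref{eq:Df}. The result is
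\begin{equation}\label{eq:T}
\|T_f\|_{3/2,a_f+\delta-\alpha}\lesssim Y^{-\delta},\qquad\|\D T_f\|_{3/2,a_f-\nu+\delta-\alpha}\lesssim Y^{-\delta/2},
\end{equation}
where the second bound is needed only for $f=p,h$.

\emph{Step 2: the state determines the solution.} Subtract the profile equations from \eqref{eq:flat}. For instance,
\[H(\rho^\flat-R)=-(q^\flat-Q)R-(q^\flat-Q)(\rho^\flat-R)+T_\rho-\eps\zeta E_\rho.\]
Apply Lemma \ref{lem:inv}(ii) with weight $a_f+\delta$ to $\rho$, $p$ and $h$ in turn. The quadratic terms are absorbed by \eqref{eq:small}. We find
\begin{equation}\label{eq:slave}
[U^\flat-U_*-U_X]_\delta\lesssim\delta_*^{1/2}\|X\|+Y^{-\delta}.
\end{equation}
This proves \eqref{eq:inner}.

\emph{Step 3: evolution of the state.} We have no good bound on $\D E_p$ or $\D E_h$, so we remove these terms before differentiating. With $S^\flat=S_{q^\flat}$, set
\[\tilde p=p^\flat+S^\flat(\eps\zeta E_p),\qquad\tilde w=\tilde p/\rho^\flat,\qquad\tilde h=h^\flat+S^\flat\Big(\eps\zeta E_h+\frac{\tilde w^2-(w^\flat)^2}r\Big).\]
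By \eqref{eq:E}, $\|\tilde f-f^\flat\|_{13/4,a_f-\nu}\lesssim Y^{-1}$ for $f=p,h$. So \eqref{eq:slave} also holds for $\tilde U=(q^\flat,\rho^\flat,\tilde p,\tilde h)$.

Now $H^\flat\tilde p=T_p$ and $H^\flat\tilde h=\tilde w^2/r+T_h$. Applying $\D$, we get
\[H^\flat\D\tilde p=-\tilde p\,\D q^\flat+\D T_p,\qquad H^\flat\D\tilde h=\frac{2\tilde w(\D\tilde p-\tilde w\D\rho^\flat)}{r\rho^\flat}-\tilde h\,\D q^\flat+\D T_h.\]
For $f=p,h$, the function $\D\tilde f$ belongs to $C^{9/4}_{a_f-\nu}$. Indeed, this is true of $\D F$ by \eqref{eq:frozen}, the difference $f^\flat-F$ is smooth with compact support, and $\tilde f-f^\flat$ is $C^1$ in $s$ with values in $C^{13/4}_{a_f-\nu}$. So both equations can be inverted with $S^\flat$.

Next, compare $\D q^\flat$ and $\D\rho^\flat$ with $\N_q(\tilde U)$ and $\N_\rho(\tilde U)$. For $|y|<Y$ they agree up to $O(Y^{-1}\jy^{a_f-\kappa})$, by \eqref{eq:ss2}. For $|y|\ge Y/2$ all of them are $O(\jy^{a_f-\kappa})$. These bounds hold in $C^{3/2}$. Together with \eqref{eq:T}, they give
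\[[\D\tilde U-\N(\tilde U)]_\sharp\lesssim Y^{-\delta/2}.\]
Subtract $\D U_*=\N(U_*)$, and use \eqref{eq:quad}, \eqref{eq:small} and \eqref{eq:slave}. We obtain
\[[\D(\tilde U-U_*)-\N'U_X]_\sharp\lesssim\delta_*^{1/2}\|X\|+Y^{-\delta/2}.\]
Also, $\D g-\D(q^\flat-Q)=(\chi-\zeta)\D(q-Q)$ is $O(Y^{-\kappa})$ in $C^{3/2}_{-\alpha}$, by \eqref{eq:rough}.

Let $\tilde X$ be defined like $X$, with $\tilde p,\tilde h$ in place of $p,h$. Then $\|\tilde X-X\|\lesssim Y^{-1}$, and we have shown that
\[\|\pa_s\tilde X-\A\tilde X\|\lesssim\delta_*^{1/2}\|\tilde X\|+Y^{-\delta/2}.\]
Duhamel's formula and Gronwall's inequality give \eqref{eq:step}.
\end{proof}

From here on, $s_k=s_0+k$.

\begin{lemma}\label{lem:close}
Suppose that \eqref{eq:B} holds up to $s_k$, and that $\|X(s_i)\|\lesssim e^{-\sigma s_i}$ for $0\le i\le k$. If $s_0$ is large, independently of $k$, then the solution is smooth and satisfies \eqref{eq:B} up to $s_{k+1}$.
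\end{lemma}
\begin{proof}
As long as \eqref{eq:B} holds and $s\le s_{k+1}$, estimate \eqref{eq:step} gives $\|X(s)\|\lesssim e^{-\sigma s}$. We return to the original variables. By \eqref{eq:inner} and \eqref{eq:qbar},
\[|f-\bar f|\lesssim\ell^{\sigma/2}d^{a_f}\qquad\text{in the shrinking disc }|x|\le\ell^{1-\omega/8}.\]
Let $x$ be outside this disc at time $t$. Let $t'$ be the time at which it left, with $t'=0$ if it was never inside. At time $t'$ the relative error is $O(\ell_0^{\sigma/2})$, and $d\approx\min\{1,|x|\}$ afterwards. By Proposition \ref{prop:time}, the change of $f-\bar f$ between $t'$ and $t$ is at most
\[Cd^{a_f-\nu}\int_{t'}^T\ell^{\nu-\kappa}dt\lesssim d^{a_f}\big(\ell(t')/d\big)^\nu\lesssim\ell_0^{\omega\nu/8}d^{a_f}\le\ell_0^{\sigma/2}d^{a_f}.\]
So $|f-\bar f|\lesssim\ell_0^{\sigma/2}d^{a_f}$ everywhere. Interpolation with Proposition \ref{prop:reg} improves \eqref{eq:B} to $\delta_*/2$. Propositions \ref{prop:reg} and \ref{prop:local} allow the solution to be continued, and the lemma follows by continuity.
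\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:spec}, we can choose $\vartheta\in(e^{-2\sigma},e^{-\sigma})$ so that $e^\A$ has no spectrum on the circle of radius $\vartheta$. The spectral projection $\Pi$ for the exterior of this circle has finite rank. We pass to an equivalent norm such that $\|X\|=\max\{\|\Pi X\|,\|(1-\Pi)X\|\}$ and
\[\|e^\A\Pi X\|\ge(\vartheta+2\iota)\|\Pi X\|,\qquad\|e^\A(1-\Pi)X\|\le(\vartheta-2\iota)\|(1-\Pi)X\|\]
for some $\iota>0$. By density, there is a space $\Y$ as in Section \ref{sec:est} which $\Pi$ maps isomorphically onto $\Pi\X$, and on which $\|(1-\Pi)\xi\|\le\frac14\|\Pi\xi\|$.

Let $N_k=\vartheta^{s_k}$, and consider the data \eqref{eq:data} with $\|\xi\|\le2N_0$. By \eqref{eq:qbar},
\[X(s_0)=\xi+O(e^{-2\sigma s_0})=\xi+o(N_0).\]
Choose $\delta_*$ small and then $s_0$ large. Lemma \ref{lem:close} and \eqref{eq:step} now give the following. If $\|X(s_i)\|\le N_i$ for all $i\le k$, then the solution exists up to $s_{k+1}$, and
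\begin{equation}\label{eq:iter}
\|X(s_{k+1})-e^\A X(s_k)\|\le\iota N_k.
\end{equation}
In particular, the bound $\|(1-\Pi)X(s_k)\|\le N_k$ holds for $k=0$ and propagates. If $\Pi=0$, this already gives $\|X(s_k)\|\le N_k$ for all $k$.

Otherwise, let $\Phi_k(\xi)=\Pi X(s_k)$, and define open subsets of $\Y$ by
\[D_0=\{\|\xi\|<2N_0:\ \|\Phi_0\|<N_0\},\qquad D_{k+1}=\{\xi\in D_k:\ \|\Phi_{k+1}\|<N_{k+1}\}.\]
We claim that $\Phi_k$ is continuous on $\overline{D_k}$, that $\|\Phi_k\|=N_k$ on $\pa D_k$, and that $\deg(\Phi_k,D_k,0)\ne0$. This holds for $k=0$, since $\Phi_0(\xi)=\Pi\xi+o(N_0)$.

Assume the claim for $k$. Then $\Phi_{k+1}$ is defined and continuous on $\overline{D_k}$. By \eqref{eq:iter}, on $\pa D_k$ every point of the segment from $e^\A\Phi_k$ to $\Phi_{k+1}$ has norm at least $(\vartheta+\iota)N_k>N_{k+1}$. So $\overline{D_{k+1}}\subset D_k$, and the claim for $k+1$ follows by homotopy and excision.

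The sets $\overline{D_k}$ are thus nonempty, compact and nested. Take $\xi$ in their intersection. The corresponding solution is smooth on $[0,T)$, satisfies \eqref{eq:B}, and has $\|X(s)\|\lesssim e^{-\sigma s}$. In the original variables,
\[\rho(0,t)=(1+A_\rho)\ell^\gamma,\qquad\operatorname{curl}\u(0,t)=2\pa_rw(0,t)=2\,\frac{1+A_p}{1+A_\rho}\,\ell^{\lambda-1}.\]
The convergence to the profiles follows from \eqref{eq:inner}. The radial velocity does not appear in the limit, because $\mu>\lambda$. Finally, $0<\omega<\kappa$ and \eqref{eq:exp} give $\frac{1-\lambda}2<\kappa<1-\lambda$. \qed

\section{Extension to higher dimensions}\label{sec:multi}
As in \cite[Section 5]{Tan}, one can add passive variables. On functions of $(x_1,x_2)$ alone, the $n$-dimensional operator $\La$ acts as the planar one. So a planar solution, with the remaining components of $\u$ set to zero, solves \eqref{eq:rho}--\eqref{eq:u} in dimension $n$. The proof of Proposition \ref{prop:local} works in any dimension, with the right hand side of \eqref{eq:G} in place of $2\det\nabla\u$. Hence this is the only smooth solution with its data.

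\begin{corollary}
Let $n\ge3$ and $\alpha\in(\alpha_0,2)$. On $\R^2\times\T^{n-2}$, there is a smooth, compactly supported perturbation of $(\rho,\u)=(1,0)$, with positive density, whose solution blows up in finite time. On $\R^n$, the same holds for bounded data with bounded derivatives and $\inf\rho_0>0$.
\end{corollary}

\section{Further discussions}\label{sec:discuss}
For the solution in Theorem \ref{thm:main}, estimate \eqref{eq:B} holds up to time $T$. Since $\gamma>1$, the density stays bounded in $C^1$, and the velocity stays bounded in $C^\lambda$. So these bounds alone do not prevent blowup in the plane.

Two questions are not settled here. The first is the range of $\alpha$. The threshold $\alpha_0$ comes from a perturbation argument and is not explicit, and we prove nothing for $\alpha\le\alpha_0$. The second is the fully periodic case. Our proof uses exact rotational symmetry, which $\T^n$ does not have. To remove it, one would have to control non-radial perturbations of a core that turns infinitely often before the blowup time.

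\end{document}
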